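\documentclass[12pt, a4paper, reqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\def\F{\mathbb F}
\def\E{\mathbb E}
\def\N{\mathcal N}
\def\D{\mathcal D}
\def\bF{\boldsymbol F}
\def\bx{\boldsymbol x}
\def\by{\boldsymbol y}
\def\bz{\boldsymbol z}
\def\bb{\boldsymbol b}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\GR}{GR}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Forms in variables from arbitrary sets]{Forms modulo a prime in variables from arbitrary sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bF=(F_1,\ldots,F_R)$ be a system of polynomials of degree $d$ in $n$ variables over $\F_p$. Suppose that $n$ is large in terms of $d$, $R$ and $\eps$, and that one explicit determinant in the leading coefficients is nonzero. We prove an asymptotic formula for the number of solutions of $\bF(\bx)=\bb$ in $A_1\times\cdots\times A_n$, valid for all sets $A_i\subseteq\F_p$ with at least $p^{1/d+\eps}$ elements. The exponent $1/d$ is best possible. The determinant condition cannot simply be omitted, and every system of large Birch rank satisfies it in almost all coordinate systems. For cubic polynomials we reach the optimal exponent $1/3$ whenever the off-diagonal trilinear part has large rank.
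\end{abstract}

\maketitle

\section{Introduction and statement of results}

The circle method counts the zeros of general forms in many variables, but usually needs the variables to run over intervals or other structured sets. Sum-product theory allows arbitrary sets, but its sharp results concern polynomials of special shape. We study a problem in which both the polynomials and the sets are general.

Let $p$ be a prime, and let $\bF=(F_1,\ldots,F_R)$ be a system of polynomials of degree $d\ge2$ in $\F_p[x_1,\ldots,x_n]$. For $A_1,\ldots,A_n\subseteq\F_p$ and $\bb\in\F_p^R$ put
\[
N_{\bF}(\bb)=\#\{\bx\in A_1\times\cdots\times A_n:\ \bF(\bx)=\bb\}.
\]
The problem is to find how small the sets may be, with $n$ independent of $p$, if their size alone is to guarantee
\begin{equation}\label{goal}
N_{\bF}(\bb)\sim p^{-R}|A_1|\cdots|A_n|.
\end{equation}
There are two obstructions. First, a fixed integer polynomial of degree $d$ misses half of all residues on $\{1,\ldots,\lfloor cp^{1/d}\rfloor\}^n$ when $c$ is small. So no exponent below $1/d$ is possible. Second, nonsingularity is not enough. The set $A$ of $x$ for which $x^d$ has a representative in $[1,p/(2n)]$ has about $p/(2n)$ elements, and $x_1^d+\cdots+x_n^d$ has no zero in $A^n$.

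For intervals the answer is classical. Deligne's theorem \cite{Del} gives \eqref{goal} for nonsingular forms in many variables and intervals of length $p^{1/2+\eps}$. Schmidt \cite{Sch}, developing the method of Birch \cite{Bir}, reached length $p^{1/d+\eps}$ for forms of large rank. That argument rests on the geometry of numbers, and does not apply to arbitrary sets.

For arbitrary sets, bilinear estimates give \eqref{goal} for particular equations when the sets are larger than $p^{1/2}$; see S\'ark\"ozy \cite{Sar} and Hart and Iosevich \cite{HI}. Bukh and Tsimerman \cite{BT} and Tao \cite{Tao} have studied general polynomials in two variables, and Tao obtains almost all residues from sets somewhat larger than $p^{15/16}$. Gowers and Karam \cite{GowKar} allow polynomials of any degree and sets of any size, but the rank that they require depends on $p$. The results below $p^{1/2}$ that we know of, with $n$ independent of $p$, concern special polynomials. The main one is a sum of products $x_1\cdots x_d$ in disjoint variables. For this form Glibichuk and Konyagin \cite{GK} obtained solubility at the exponent $1/d+\eps$, and \eqref{goal} follows from the multilinear estimate of Bourgain \cite{Bou}.

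We prove \eqref{goal} at the optimal exponent for general systems of every degree. By the \emph{Birch rank} of $\bF$ we mean the least codimension of $\{\nabla H=\boldsymbol 0\}$, where $H$ runs over the nontrivial $\overline{\F}_p$-linear combinations of the leading forms of $F_1,\ldots,F_R$. A single nonsingular form has Birch rank $n$ if $p>d$.

\begin{theorem}\label{Thm1}
Let $d\ge2$ and $\eps>0$. There is a constant $C=C(d,\eps)$ with the following property. Suppose that
\begin{equation}\label{nlarge}
n\ge CR^{d4^{d-2}}.
\end{equation}
Then there is a nonzero integer polynomial $\Delta$ in the coefficients of the leading forms, independent of $p$, such that the following hold.

{\rm (i)} If $\Delta(\bF)\ne0$ in $\F_p$, then
\[
N_{\bF}(\bb)=p^{-R}|A_1|\cdots|A_n|\,\bigl(1+O(p^{-1})\bigr)
\]
for all $\bb$ and all sets $A_i\subseteq\F_p$ with $|A_i|\ge p^{1/d+\eps}$.

{\rm (ii)} If $p>d$ and the Birch rank of $\bF$ is at least $CR^{d4^{d-2}}$, then $\Delta(\bF\circ g)\ne0$ for all but a proportion $O(p^{-1})$ of the matrices $g\in\mathrm{GL}_n(\F_p)$.

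The implied constants depend only on $n$, $d$ and $\eps$.
\end{theorem}

By the first obstruction, the exponent $1/d$ cannot be lowered for any fixed integer system. By the second, some coordinate systems have to be excluded in (ii). The polynomial $\Delta$ is the determinant \eqref{Delta} below.

\medskip

Theorem \ref{Thm1} comes from a bound for exponential sums, which requires some notation. Let $F$ have degree $d$, and let $I_1,\ldots,I_d$ be disjoint subsets of $\{1,\ldots,n\}$. Write $\Gamma$ for the sum of those terms of $F$ whose monomials are $x_{i_1}\cdots x_{i_d}$ with $i_j\in I_j$. This is a multilinear form in $d$ blocks of variables. With $\partial_i=\partial/\partial x_i$, put
\[
\D_j=\Span\{\partial_{i_1}\cdots\partial_{i_j}\Gamma:\ i_1\in I_1,\ldots,i_j\in I_j\},
\]
so that $\D_0$ is spanned by $\Gamma$. For $\Gamma\ne0$ we define the \emph{derivative rank}
\begin{equation}\label{rho}
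\rho(\Gamma)=\min_{0\le j\le d-2}\ \min_{0\ne G\in\D_j}\dim\Span\{\partial_iG:\ i\in I_{j+1}\}.
\end{equation}
For $d=2$ this is the rank of a matrix. The form $\mathrm{Tr}(y_1\cdots y_d)$ on $\F_{p^m}$ has derivative rank $m$ in every basis. Finally, write $e_p(t)=e^{2\pi it/p}$ and
\[
S_F=\frac1{|A_1|\cdots|A_n|}\sum_{\bx\in A_1\times\cdots\times A_n}w_1(x_1)\cdots w_n(x_n)\,e_p(F(\bx)),
\]
where the $w_i$ are arbitrary complex weights with $|w_i|\le1$.

\begin{theorem}\label{Thm2}
Let $d\ge2$, $\eps>0$ and $K\ge1$. Suppose that $|A_i|\ge p^{\alpha_j}$ for $i\in I_j$, where
\[
\alpha_j\ge\eps\quad(1\le j\le d),\qquad \alpha_1+\cdots+\alpha_d\ge1+\eps.
\]
If $\rho(\Gamma)\ge C_1K^{4^{d-2}}$ for a suitable $C_1=C_1(d,\eps)$, then $S_F\ll_{n,d,\eps}p^{-K}$.
\end{theorem}

The condition on the $\alpha_j$ is that of Bourgain \cite{Bou} for a single monomial. The point of Theorem \ref{Thm2} is that the saving can be any prescribed power of $p$.

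In degree three a weaker hypothesis suffices. The \emph{geometric rank} $\GR(\Gamma)$ of Kopparty, Moshkovitz and Zuiddam \cite{KMZ} is the codimension, over $\overline{\F}_p$, of the variety of $(\by_2,\ldots,\by_d)$ for which the linear form $\Gamma(\,\cdot\,,\by_2,\ldots,\by_d)$ is zero.

\begin{theorem}\label{Thm3}
Let $d\ge3$, $\eps>0$ and $K\ge1$. Suppose that $|A_i|\ge p^{1/3+\eps}$ for all $i$. If $\GR(\Gamma)\ge C_2K^8$ for a suitable $C_2=C_2(d,\eps)$, then $S_F\ll_{n,d,\eps}p^{-K}$.
\end{theorem}

For trilinear forms large geometric rank is also necessary, since the normalized complete sum is at least $p^{-O(\GR(\Gamma))}$ by \cite{AKZ, CM}. For $d\ge4$ we have not been able to reach the exponent $1/d$ under a hypothesis on geometric rank alone. We do not expect the powers of $R$ and $K$ in these theorems to be optimal.

Let us deduce part (i) of Theorem \ref{Thm1}. Put $m=\lceil C_1(R+1)^{4^{d-2}}\rceil$ and $M=Rm^{d-1}$. Choose $C$ so that the right side of \eqref{nlarge} is at least $dM$, and take $|I_1|=\cdots=|I_{d-1}|=m$ and $|I_d|=M$. Define
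\begin{equation}\label{Delta}
\Delta(\bF)=\det\bigl(\partial_{i_1}\cdots\partial_{i_d}F_s\bigr),
\end{equation}
where the $M$ rows are indexed by $(s,i_1,\ldots,i_{d-1})$ and the $M$ columns by $i_d$. Suppose that $\Delta(\bF)\ne0$, and let $F=\boldsymbol a\cdot\bF$ with $\boldsymbol a\in\F_p^R\setminus\{\boldsymbol 0\}$. Then the $m^{d-1}$ linear forms $\partial_{i_1}\cdots\partial_{i_{d-1}}\Gamma$ are independent. A relation among the $\partial_iG$ in \eqref{rho} would give a relation among these forms on further differentiation, and so $\rho(\Gamma)=m$. Part (i) now follows from orthogonality and Theorem \ref{Thm2} with $K=R+1$. Part (ii) is proved in \S8.

\section{Outline of the proof of Theorem \ref{Thm2}}

Repeated use of Cauchy's inequality removes the weights, together with all terms of $F$ outside $\Gamma$. It leaves the mean value
\[
\E\,e_p(\Gamma(\by_1,\ldots,\by_d)),
\]
in which all coordinates are independent and have small atoms. If we freeze all but one coordinate in each block, Bourgain's theorem saves a small power of $p$. We need to save more than $p^R$, and the small savings from different coordinates do not multiply, because $\Gamma$ mixes them.

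Instead we absorb the blocks one at a time. After $j$ steps the first $j$ blocks have been replaced by a random form in a subspace of $\D_j$. Its law gives mass at most $p^{-\gamma c}$ to every affine subspace of codimension $c$, where $\gamma$ is close to $\alpha_1+\cdots+\alpha_j$. After $d-1$ steps we have $\gamma+\alpha_d>1$, and Fourier inversion saves a power of $p$ proportional to the dimension.

Each step has two ingredients. The first, Proposition \ref{prop}, is an estimate for trilinear sums with phase $a\langle x,y\rangle$, where $a$ is a scalar and $x,y$ are vectors. It holds under the optimal condition on the sizes, and the exponent that it saves does not depend on the dimension. The second, Lemma \ref{lem/local}, converts a mean value as small as $p^{-K}$ into many separate mean values of size $p^{-\eta}$ with $\eta$ small, to which the first ingredient applies.

\medskip

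The preliminary lemmas are in \S3. We prove the trilinear estimate in \S4 and draw two consequences in \S5. The localization lemma occupies \S6. Theorem \ref{Thm2} is proved in \S7, and the remaining assertions in \S8.

Throughout, a \emph{measure} is a nonnegative function $\mu$ on a finite set, with total mass $|\mu|$ and largest atom $\|\mu\|_\infty$. Vector spaces are finite dimensional over $\F_p$, and a \emph{flat} is an affine subspace. For $\mu$ on $V$ and $g\in V^*$ we write $\widehat\mu(g)=\sum_x\mu(x)e_p(\langle x,g\rangle)$. The words ``$p$ is large'' mean that $p$ exceeds a bound depending on the dimensions and on the parameters $d,\eps,\delta,\eta,K$, but not on the forms or measures. The theorems are trivial for bounded $p$.

\section{Sums over products and spread measures}

The only deep result that we use is the case of three sets in Bourgain's theorem \cite[Theorem A]{Bou}. For $0<\kappa<1/4$ there is $\kappa'>0$ such that, if $p$ is sufficiently large, $|B_i|>p^\kappa$ and $|B_1||B_2||B_3|>p^{1+\kappa}$, then
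\[
\Bigl|\sum_{x_1\in B_1}\sum_{x_2\in B_2}\sum_{x_3\in B_3}e_p(x_1x_2x_3)\Bigr|<p^{-\kappa'}|B_1||B_2||B_3|.
\]
A probability measure whose atoms are at most $1/N$ is a convex combination of uniform measures on sets of size $\lfloor N\rfloor$. Hence we have the following form of the theorem.

\begin{lemma}\label{lem/Bou}
For every $\kappa>0$ there is $\kappa''>0$ with the following property. If $x_1,x_2,x_3\in\F_p$ are independent, with atoms at most $p^{-a_1},p^{-a_2},p^{-a_3}$, where $a_i\ge\kappa$ and $a_1+a_2+a_3\ge1+\kappa$, then $\E\,e_p(x_1x_2x_3)\ll_\kappa p^{-\kappa''}$.
\end{lemma}

\begin{definition}
A probability measure $\mu$ on a flat $U$, or a random vector with this law, is $\gamma$-spread on $U$ if $\mu(U')\le p^{-\gamma(\dim U-\dim U')}$ for every flat $U'\subseteq U$.
\end{definition}

\begin{lemma}\label{lem/spread}
Let $T_1,\ldots,T_k$ be independent, with $T_i$ being $\gamma$-spread on a vector space $W_i$. Let $L_i:W_i\to V$ be linear maps. Then $\sum_iL_iT_i$ is $\gamma$-spread on $\sum_iL_iW_i$.
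\end{lemma}

\begin{proof}
We may suppose that $V=\sum_iL_iW_i$. On passing to a quotient, it suffices to show that each value is taken with probability at most $p^{-\gamma\dim V}$. Put $V_i=\sum_{l\le i}L_lW_l$. Once $T_{i+1},\ldots,T_k$ are given, prescribing the sum modulo $V_{i-1}$ confines $T_i$ to a flat of codimension $\dim V_i-\dim V_{i-1}$, or to the empty set. We multiply the resulting bounds for $i=k,\ldots,1$.
\end{proof}

In particular, a vector with independent coordinates, whose atoms are at most $p^{-\alpha}$, is $\alpha$-spread.

Let $\lambda_i$ be the law of the difference of two independent uniform elements of $A_i$. Then
\begin{equation}\label{lambda}
\|\lambda_i\|_\infty\le|A_i|^{-1},\qquad0\le\widehat\lambda_i\le1.
\end{equation}
Let $\by_j=(y_i)_{i\in I_j}$, where the $y_i$ are independent with laws $\lambda_i$. The next lemma is the usual removal of weights by Cauchy's inequality, as in \cite{BNS}; for forms with arithmetic weights see \cite[\S\S7--8]{LX}.

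\begin{lemma}\label{lem/Cauchy}
We have $|S_F|^{2^d}\le\E\,e_p(\Gamma(\by_1,\ldots,\by_d))$.
\end{lemma}

\begin{proof}
Fix the variables outside $I_1\cup\cdots\cup I_d$. Since $F$ has degree $d$, every monomial of $F-\Gamma$ omits one of the $d$ blocks, and so does each weight. The summand is therefore $e_p(\Gamma)b_1\cdots b_d$, where $|b_j|\le1$ and $b_j$ does not depend on the $j$th block. Apply Cauchy's inequality $d$ times, the $j$th application duplicating the $j$th block and removing $b_j$. The $2^d$th power of the absolute value of the average is then at most the mean of
\[
e_p\Bigl(\sum_{\omega\in\{0,1\}^d}(-1)^{\omega_1+\cdots+\omega_d}\Gamma(\bx_1^{\omega_1},\ldots,\bx_d^{\omega_d})\Bigr)
=e_p\bigl(\Gamma(\bx_1^0-\bx_1^1,\ldots,\bx_d^0-\bx_d^1)\bigr).
\]
This bound does not depend on the fixed variables.
\end{proof}

\section{A key proposition on inner products}

In this section and the next we fix $0<\delta<1$, and $\lambda$ is a probability measure on $\F_p$ with
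\[
\|\lambda\|_\infty\le p^{-\alpha},\qquad\delta\le\alpha\le1.
\]
For measures $\mu$ on $V$ and $\nu$ on $V^*$ define
\[
\N(\mu,\nu)=\sum_{a\in\F_p}\lambda(a)\max_{|u|,|v|\le1}\Bigl|\sum_{x,y}\mu(x)\nu(y)u(x)v(y)e_p(a\langle x,y\rangle)\Bigr|,
\]
where $u$ and $v$ are complex-valued functions. This quantity is symmetric in $\mu$ and $\nu$, positively homogeneous and subadditive in each, and at most $|\mu||\nu|$.

Suppose that $\mu$ is supported on a flat $x_0+W$. Let $\mu'$ be its translate to $W$, and let $\nu'$ be the image of $\nu$ under the restriction map $V^*\to W^*$. Then
\begin{equation}\label{reduce}
\N(\mu,\nu)\le\N(\mu',\nu').
\end{equation}
To see this, absorb $e_p(a\langle x_0,y\rangle)$ into $v(y)$ and average over the fibres of the restriction map.

\begin{proposition}\label{prop}
Put $\tau=\delta/8$ and $\theta_r=r(1-\alpha+\delta)-\delta/2$. There are constants $\eta_0=\eta_0(\delta)>0$ and $c_r=c_r(\delta)$ with the following property. Let $\dim V=r\ge1$, and let $\mu$ and $\nu$ be measures on $V$ and $V^*$ of total mass at most $1$. Suppose that both give mass at most $p^{-\tau}$ to every affine hyperplane, and that
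\[
\|\mu\|_\infty\|\nu\|_\infty\le p^{-\theta_r}.
\]
Then $\N(\mu,\nu)\le c_rp^{-\eta_0}$.
\end{proposition}

Bounds for the product of the sizes of two spanning sets with restricted inner products were proved, also by induction on the dimension, by Kupavskii and Weltge \cite{KW}. In their setting all inner products are $0$ or $1$.

\begin{proof}
Write $h=1-\alpha$. First let $r=1$. If $|\mu|$ or $|\nu|$ is below $p^{-\tau/2}$, then $\N(\mu,\nu)\le p^{-\tau/2}$. Otherwise we normalize both measures. Their largest atoms are then at most $p^{-\tau/2}$, with product at most $p^{-h-3\tau}$. Two applications of Cauchy's inequality give
\[
\N(\mu,\nu)^4\le\E\,e_p\bigl(a(x-x')(y-y')\bigr),
\]
where the five variables are independent with the obvious laws. Lemma \ref{lem/Bou} applies with $\kappa=\tau/2$. This determines $c_1$ and $\eta_0$, and we may assume that $\eta_0\le\tau/4$.

Now let $r\ge2$, and assume the result in all smaller dimensions with this same $\eta_0$. Put
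\[
c'=2\max(1,c_1,\ldots,c_{r-1}),\qquad N=\lceil2r(r+1)/\tau\rceil,\qquad c_r=2^{N+1}c',
\]
and suppose that $\N(\mu,\nu)>c_rp^{-\eta_0}$. For $0\le w<r$ let $m_w(\mu)$ be the largest mass of a flat of dimension $w$.

We begin by regularizing the measures. Suppose that, for some $w$, the restriction $\widetilde\mu$ of $\mu$ to some subset satisfies
\begin{equation}\label{replace}
m_w(\widetilde\mu)\le p^{-\tau}m_w(\mu),\qquad\N(\widetilde\mu,\nu)\ge\tfrac12\N(\mu,\nu).
\end{equation}
Then we replace $\mu$ by $\widetilde\mu$. We treat $\nu$ likewise, and repeat. None of the $2r$ numbers $m_w(\mu),m_w(\nu)$ ever increases, and they lie in $[p^{-r-1},1]$ as long as $\N(\mu,\nu)\ge p^{-1}$. So the process stops after at most $N$ replacements. The hypotheses still hold, no further replacement is possible, and
\begin{equation}\label{large}
\N(\mu,\nu)>2c'p^{-\eta_0}.
\end{equation}
Write $m_w(\mu)=p^{-s_w}$ and $m_w(\nu)=p^{-t_w}$. We shall prove that $s_0+t_0<\theta_r$, contrary to hypothesis.

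Our first claim is that
\begin{equation}\label{hyper}
s_{r-1}\le h+\tau,\qquad t_{r-1}\le h+\tau.
\end{equation}
By Cauchy's inequality,
\[
\N(\mu,\nu)^2\le\sum_{y,y'}\nu(y)\nu(y')\sum_a\lambda(a)|\widehat\mu(a(y-y'))|.
\]
The terms with $y=y'$ contribute at most $p^{-\tau}$. For $g\ne0$, Parseval's identity gives
\[
\sum_a\lambda(a)|\widehat\mu(ag)|^2\le p^{1-\alpha}\sum_{b\in\F_p}\mu(\{x:\langle x,g\rangle=b\})^2\le p^{h-s_{r-1}}.
\]
If $s_{r-1}>h+\tau$, it follows that $\N(\mu,\nu)^2\le2p^{-\tau/2}$, which contradicts \eqref{large}. This and symmetry prove \eqref{hyper}.

Call $w\in\{1,\ldots,r-1\}$ a \emph{jump} of $\mu$ if $s_{w-1}-s_w\ge2\tau$, and define jumps of $\nu$ in the same way. Our second claim is that
\begin{equation}\label{jump}
\begin{aligned}
s_0-s_w+t_{r-w}&\le\theta_w+\tau&&\text{if $w$ is a jump of $\mu$},\\
t_0-t_w+s_{r-w}&\le\theta_w+\tau&&\text{if $w$ is a jump of $\nu$}.
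\end{aligned}
\end{equation}
Let $w$ be a jump of $\mu$. As long as some flat of dimension $w$ has remaining mass above $p^{-s_w-\tau}$, remove that piece of $\mu$. The final remainder satisfies the first condition in \eqref{replace}, and so fails the second. By subadditivity one of the pieces, normalized to a probability measure $\mu_1$, has
\[
\N(\mu_1,\nu)\ge\tfrac12\N(\mu,\nu)>c_wp^{-\eta_0}.
\]
Apply \eqref{reduce} to this piece. The measure $\mu_1'$ has atoms at most $p^{-s_0+s_w+\tau}$, and gives mass at most $p^{-s_{w-1}+s_w+\tau}\le p^{-\tau}$ to hyperplanes. The measure $\nu'$ has atoms at most $p^{-t_{r-w}}$, and gives mass at most $p^{-\tau}$ to hyperplanes. The result in dimension $w$ forces $s_0-s_w-\tau+t_{r-w}<\theta_w$. This and symmetry prove \eqref{jump}.

If neither measure has a jump, then \eqref{hyper} gives
\[
s_0+t_0\le2h+4\tau r<\theta_r.
\]
Otherwise we may suppose that $\mu$ has a jump. Let $w$ be its largest jump, and put $q=r-w$. By \eqref{jump},
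\begin{equation}\label{total}
s_0+t_0\le\theta_w+\tau+X,\qquad X=s_w+t_0-t_q.
\end{equation}
If $\nu$ has no jump in $[1,q]$, then \eqref{hyper} gives
\[
X\le h+\tau+2\tau(q-1)+2\tau q\le\theta_q.
\]
If it has one, let $w'$ be the largest. Then $t_{w'}-t_q$ and $s_w-s_{r-w'}$ are both at most $2\tau(q-w')$, and \eqref{jump} gives
\[
X\le\theta_{w'}+\tau+4\tau(q-w')\le\theta_q+\tau.
\]
In both cases \eqref{total} yields
\[
s_0+t_0\le\theta_w+\theta_q+2\tau=\theta_r-\delta/2+2\tau<\theta_r,
\]
which is the required contradiction.
\end{proof}

\section{Large values and a gain in spreadness}

Put $\eta_1=\eta_0/2$. Let $\nu$ be $\gamma$-spread on a vector space $W$, where
\begin{equation}\label{range}
\gamma\ge\delta,\qquad\alpha+\gamma\le1.
\end{equation}
For $g\in W^*$ define
\begin{equation}\label{psi}
\psi(g)=\sum_a\lambda(a)|\widehat\nu(ag)|^2.
\end{equation}
Thus $0\le\psi\le1$, and $\psi$ is the Fourier transform of the law of $a(\xi-\xi')$, where $a,\xi,\xi'$ are independent with laws $\lambda,\nu,\nu$. For every $b\in\F_p$, Cauchy's inequality gives
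\begin{equation}\label{link}
\Bigl|\sum_\xi\nu(\xi)\widehat\lambda(\langle\xi,g\rangle+b)\Bigr|^2
=\Bigl|\sum_a\lambda(a)e_p(ab)\widehat\nu(ag)\Bigr|^2\le\psi(g).
\end{equation}

\begin{lemma}\label{lem/large}
Let $E=\{g\in W^*:\psi(g)\ge p^{-\eta_1}\}$ and $\beta=1-\alpha-\gamma+\delta$. If $p$ is large, then
\[
|E\cap U|\le p^{\beta\dim U}
\]
for every flat $U\subseteq W^*$.
\end{lemma}

\begin{proof}
Let $U=g_0+Y$ be a counterexample of least dimension $r$, so that $r\ge1$. Let $\mu$ be the uniform probability measure on $E\cap U$. Its atoms are at most $p^{-\beta r}$. By minimality, each hyperplane of $U$ has mass at most $p^{-\beta}\le p^{-\delta}$. The image of $\nu$ under the surjection $W\to Y^*$ is $\gamma$-spread, and $(\beta+\gamma)r\ge\theta_r$. Hence \eqref{reduce} and Proposition \ref{prop} give $\N(\mu,\nu)\le c_rp^{-\eta_0}$. On the other hand,
\[
\N(\mu,\nu)\ge\sum_a\lambda(a)\sum_g\mu(g)|\widehat\nu(ag)|\ge\sum_g\mu(g)\psi(g)\ge p^{-\eta_1}.
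\]
These bounds are incompatible for large $p$.
\end{proof}

\begin{lemma}\label{lem/gain}
Let $m\ge(\dim W)/\eta_1$ be an integer, and let $T$ be the sum of $m$ independent copies of $a(\xi-\xi')$. If $p$ is large, then $T$ is $(\alpha+\gamma-2\delta)$-spread on $W$.
\end{lemma}

\begin{proof}
Let $U\subseteq W$ be a flat of codimension $c\ge1$, and let $Y\subseteq W^*$ be the space of linear forms that are constant on $U$. By orthogonality and Lemma \ref{lem/large},
\[
\Pr(T\in U)\le p^{-c}\sum_{g\in Y}\psi(g)^m\le p^{-c}\bigl(p^{\beta c}+p^{c-\eta_1m}\bigr)\le2p^{-(\alpha+\gamma-\delta)c}.
\]
This suffices once $p^\delta\ge2$.
\end{proof}

\section{A localization lemma for mean values}

The proof of the next lemma alternates two known devices. One is conditioning on a few coordinates, as in Raghavendra and Tan \cite{RT}. The other is a version for flats of the density-restoring partition of G\"o\"os, Pitassi and Watson \cite{GPW}. It will be important that the codimension obtained does not depend on $\eta$ or $D$.

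\begin{lemma}\label{lem/local}
Let $K,D\ge1$, $0<\eta\le1$ and $0<\delta<\gamma\le1$. Let $\mu$ be $\gamma$-spread on $V$. Let $g_1,\ldots,g_n$ be random variables, not necessarily independent, each taking at most $p^D$ values. Let $\phi_i(\xi,g)\in[0,1]$, and suppose that
\begin{equation}\label{hyp}
\E\sum_{\xi\in V}\mu(\xi)\prod_{i=1}^n\phi_i(\xi,g_i)\ge p^{-K}.
\end{equation}
Put $L=2K/\eta$ and $K'=L(D+7K/\delta)$. If $p$ is large, then there are a flat $U$ of codimension at most $2K/\delta$, a $(\gamma-\delta)$-spread measure $\nu$ on $U$, and a set $I$ of at most $L$ indices, such that
\begin{equation}\label{concl}
\Pr\Bigl(\sum_\xi\nu(\xi)\phi_i(\xi,g_i)\ge p^{-\eta}\ \text{ for all }i\notin I\Bigr)\ge p^{-K'}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\gamma'=\gamma-\delta$ and $\ell=(\log p)^2$. With probability at least $p^{-K}/2$, the sum over $\xi$ in \eqref{hyp} is at least $p^{-K}/2$. Fix such a value of $(g_1,\ldots,g_n)$.

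A \emph{state} is a triple $(I,U,\sigma)$, consisting of a set of indices, a flat, and a nonzero measure $\sigma\le\mu$ supported on that flat. To it we attach
\[
f(\xi)=\prod_{i\notin I}\phi_i(\xi,g_i),\qquad
v=\frac1{|\sigma|}\sum_\xi\sigma(\xi)f(\xi),\qquad
\Psi=p^{\gamma'\codim U}\,v\,|\sigma|.
\]
The initial state is $(\varnothing,V,\mu)$, where $v=\Psi\ge p^{-K}/2$. There are two operations.

\emph{Splitting.} Choose a flat $U_1\subseteq U$ maximizing $\sigma(U_1)p^{\gamma'e_1}$, where $e_1$ is its codimension in $U$, and let $\sigma_1$ be the restriction of $\sigma$ to $U_1$. Repeat with $\sigma-\sigma_1$, and so on, breaking ties by a fixed rule. This gives a decomposition $\sigma=\sum_j\sigma_j$ that depends only on $U$ and $\sigma$. Put $u_j=\sum_{l\ge j}|\sigma_l|/|\sigma|$. By maximality, $\sigma_j/|\sigma_j|$ is $\gamma'$-spread on $U_j$, and
\begin{equation}\label{piece}
|\sigma_j|p^{\gamma'e_j}\ge u_j|\sigma|.
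\end{equation}
Let $v_j$ be the mean of $f$ with respect to $\sigma_j/|\sigma_j|$, and let $t=\max_ju_jv_j$. Then
\[
v=\sum_j(u_j-u_{j+1})v_j\le\int_0^1\min(1,t/u)\,du=t\bigl(1+\log(1/t)\bigr).
\]
If $v\ge p^{-2K}$ and $p$ is large, this implies $t\ge v/\ell$. We pass to the state $(I,U_j,\sigma_j)$ for a $j$ with $u_jv_j=t$. The new value of $v$ is at least $v/\ell$, and by \eqref{piece} the new value of $\Psi$ is at least $\Psi/\ell$.

\emph{Conditioning.} If some $i\notin I$ has $\sum_\xi\sigma(\xi)\phi_i(\xi,g_i)<p^{-\eta}|\sigma|$, we add $i$ to $I$ and multiply $\sigma$ by $\phi_i(\,\cdot\,,g_i)$. This leaves $\Psi$ unchanged, and multiplies $v$ by more than $p^\eta$.

We split once. Then, for as long as conditioning is possible, we condition and split again. Since $p^\eta/\ell\ge p^{3\eta/4}$, we have $v\ge\frac12p^{-K+3\eta s/4}$ after the $s$th conditioning. Thus $v\ge p^{-2K}$ before every splitting. Since $v\le1$, there are at most $L$ conditionings. It follows that every state encountered satisfies
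\[
p^{-2K}\le\tfrac12p^{-K}\ell^{-L-1}\le\Psi\le p^{\gamma'\codim U}\mu(U)\le p^{-\delta\codim U}.
\]
Hence $\codim U\le2K/\delta$ and $|\sigma|\ge p^{-4K/\delta}$ throughout. In the final state $\nu=\sigma/|\sigma|$ is $\gamma'$-spread, and the event in \eqref{concl} holds.

It remains to count the final states as $(g_1,\ldots,g_n)$ varies. Given the current state, a conditioning has at most $np^D$ possible outcomes. A splitting has at most $p^{4K/\delta}$, by the lower bound for $|\sigma|$. So there are at most $(L+1)n^Lp^{L(D+6K/\delta)}$ final states. Since $LK/\delta\ge2K$ and $p$ is large, one of them is reached with probability at least $p^{-K'}$.
\end{proof}

\section{Multilinear mean values and proof of Theorem \ref{Thm2}}

By decreasing $\eps$ and then the $\alpha_j$, we may assume that
\[
\eps\le1/d,\qquad\alpha_j\ge\eps,\qquad\alpha_1+\cdots+\alpha_d=1+\eps.
\]
Put
\[
\delta=\frac\eps{3d},\qquad\gamma_j=\alpha_1+\cdots+\alpha_j-3(j-1)\delta\quad(1\le j\le d-1).
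\]
Then $\gamma_j\ge\eps\ge2\delta$, and $\gamma_j+\alpha_{j+1}\le1$ for $j\le d-2$. For a probability measure $\mu$ on $\D_j$ define
\[
B(\mu)=\sum_{G\in\D_j}\mu(G)\,\E\,e_p\bigl(G(\by_{j+1},\ldots,\by_d)\bigr).
\]

\begin{lemma}\label{lem/main}
There are constants $b_j=b_j(d,\eps)$, for $1\le j\le d-1$, with the following property. Let $V\subseteq\D_j$ be a subspace of dimension $D\ge4/\delta$, and let $\mu$ be $\gamma_j$-spread on $V$. If $\rho(\Gamma)\ge b_jD^{4^{d-1-j}}$ and $p$ is large, then
\[
B(\mu)<p^{-\delta D/4}.
\]
\end{lemma}

\begin{proof}
We argue by downward induction on $j$. For $j=d-1$ the space $V$ consists of linear forms $\sum_{i\in I_d}g_iy_i$. Choose $D$ indices whose coefficients $g_i$ give coordinates on $V$. By \eqref{lambda} we may discard the factors $\widehat\lambda_i(g_i)$ belonging to the other indices. Since $\sum_g\widehat\lambda_i(g)=p\lambda_i(0)\le p^{1-\alpha_d}$, we get
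\[
B(\mu)\le p^{-(\gamma_{d-1}+\alpha_d-1)D}\le p^{-\delta D}.
\]

Now let $j\le d-2$, and suppose that $B(\mu)\ge p^{-K_0}$, where $K_0=\delta D/4\ge1$. Write $\by'=(\by_{j+2},\ldots,\by_d)$. For $i\in I_{j+1}$ define a random $g_i\in V^*$ by
\[
\langle G,g_i\rangle=(\partial_iG)(\by').
\]
Averaging over $\by_{j+1}$ gives
\[
B(\mu)=\E\sum_{G\in V}\mu(G)\prod_{i\in I_{j+1}}\widehat\lambda_i(\langle G,g_i\rangle).
\]
Put $m=\lceil D/\eta_1\rceil$ and $\eta=\delta/(16m)$, and apply Lemma \ref{lem/local} with $K_0$ in place of $K$. We obtain $U$, $\nu$ and $I$, with
\[
\codim U\le D/2,\qquad|I|\le K'\ll_{d,\eps}D^3.
\]
Let $W\ne0$ be the subspace parallel to $U$, and translate $\nu$ to $W$. Define $\psi_i$ by \eqref{psi} with $\lambda=\lambda_i$. Condition \eqref{range} holds with $\alpha=\alpha_{j+1}$ and $\gamma=\gamma_j-\delta$. By \eqref{concl} and \eqref{link},
\begin{equation}\label{event}
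\Pr\bigl(\psi_i(g_i|_W)\ge p^{-2\eta}\ \text{ for all }i\in I_{j+1}\setminus I\bigr)\ge p^{-K'}.
\end{equation}

Let $k=\lfloor8K'/\delta\rfloor+1$. If $b_j$ is large enough, then $\rho(\Gamma)\ge k+|I|$. Take any nonzero $G_0\in W$. By \eqref{rho} there is a set $J\subseteq I_{j+1}\setminus I$ of size $k$ such that the forms $\partial_iG_0$, $i\in J$, are independent. The space
\[
V'=\sum_{i\in J}\partial_iW\subseteq\D_{j+1}
\]
therefore has dimension $D'$ satisfying
\begin{equation}\label{dim}
4/\delta\le k\le D'\le kD\ll_{d,\eps}D^4.
\end{equation}

Let $T_i\in W$, for $i\in J$, be independent random forms whose laws have Fourier transforms $\psi_i^m$. By Lemma \ref{lem/gain} each is $\gamma_{j+1}$-spread on $W$. By Lemma \ref{lem/spread}, the law $\mu'$ of $\sum_{i\in J}\partial_iT_i$ is $\gamma_{j+1}$-spread on $V'$. Since the $\psi_i$ are nonnegative, \eqref{event} gives
\[
B(\mu')=\E\prod_{i\in J}\psi_i(g_i|_W)^m\ge p^{-K'-2\eta mk}=p^{-K'-\delta k/8}>p^{-\delta D'/4}.
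\]
By \eqref{dim}, a large enough $b_j$ ensures that $\rho(\Gamma)\ge b_{j+1}(D')^{4^{d-2-j}}$. The last inequality then contradicts the inductive hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
We show that there is a constant $b_0=b_0(d,\eps)\ge1$ such that, for $K\ge1$ and large $p$,
\begin{equation}\label{mean}
\rho(\Gamma)\ge b_0K^{4^{d-2}}\quad\Longrightarrow\quad\E\,e_p(\Gamma(\by_1,\ldots,\by_d))<p^{-K}.
\end{equation}
Let $D=\lceil4K/\delta\rceil$. For large $b_0$ we have $\rho(\Gamma)\ge D$, so there is a set $J\subseteq I_1$ of size $D$ for which the forms $\partial_i\Gamma$ are independent. The law $\mu$ of $\sum_{i\in J}y_i\partial_i\Gamma$ is $\alpha_1$-spread on their span. By \eqref{lambda},
\[
\E\,e_p(\Gamma)=\E\prod_{i\in I_1}\widehat\lambda_i(\partial_i\Gamma)\le\E\prod_{i\in J}\widehat\lambda_i(\partial_i\Gamma)=B(\mu).
\]
Now \eqref{mean} follows from Lemma \ref{lem/main} with $j=1$. The theorem follows from Lemma \ref{lem/Cauchy} and \eqref{mean}, with $2^dK$ in place of $K$. Since $\rho(\Gamma)\le n$, the dependence of the constants on $K$ is absorbed in their dependence on $n$.
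\end{proof}

\section{Forms of large rank and proofs of Theorems \ref{Thm3} and \ref{Thm1}}

\subsection{Trilinear forms}
Let $0<\eps\le1/3$, $\alpha=(1+\eps)/3$ and $\delta=\eps/9$. Let $\Gamma(\bx,\by,\bz)$ be a trilinear form. We suppose that all coordinates are independent, with laws $\lambda_i$ as in \eqref{lambda} and $\|\lambda_i\|_\infty\le p^{-\alpha}$.

\begin{lemma}\label{lem/tri}
Let $K\ge1$. If $\E\,e_p(\Gamma)\ge p^{-K}$ and $p$ is large, then $\GR(\Gamma)\ll_\eps K^8$.
\end{lemma}

\begin{proof}
Write $\Gamma=\sum_iy_i\Gamma_i(\bx,\bz)$, and put $D=\lceil b_0K^4\rceil$ with $b_0=b_0(3,\eps)$. Choose a maximal set $J$ such that every nontrivial combination of the bilinear forms $\Gamma_j$, $j\in J$, has rank at least $D$.

By \eqref{lambda}, deleting the terms with $i\notin J$ does not decrease $\E\,e_p(\Gamma)$. If $|J|\ge D$, the remaining form has derivative rank at least $D$ when $\by$ is taken as the first block. This contradicts \eqref{mean}, so $|J|<D$. By maximality we can write
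\[
\Gamma_i=\Gamma_i'+\sum_{j\in J}c_{ij}\Gamma_j
\]
for every $i$, with $\Gamma_i'$ of rank less than $D$. Summing over the possible values $t_j$ of the $\Gamma_j(\bx,\bz)$ gives
\[
p^{-K}\le\E\prod_i\widehat\lambda_i(\Gamma_i(\bx,\bz))\le\sum_{\boldsymbol t\in\F_p^J}\E\prod_i\widehat\lambda_i\Bigl(\Gamma_i'(\bx,\bz)+\sum_jc_{ij}t_j\Bigr).
\]
One term on the right is at least $p^{-K-D}$. We apply Lemma \ref{lem/local} to this term, with $K+D$ in place of $K$ and $\eta=\eta_1/2$. Here $\mu$ is the law of $\bx$, and $g_i=\Gamma_i'(\,\cdot\,,\bz)$ takes at most $p^D$ values. We obtain a flat parallel to a subspace $W$, and a set $I$, with
\[
\codim W\ll_\eps D,\qquad|I|\ll_\eps D,\qquad K'\ll_\eps D^2.
\]

Translate the resulting measure to $W$, and let $E_i\subseteq W^*$ be the set of Lemma \ref{lem/large} for $\lambda=\lambda_i$ and $\gamma=\alpha-\delta$. In that lemma we now have
\[
\beta=1-2\alpha+2\delta\le\alpha-\delta.
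\]
By \eqref{concl} and \eqref{link}, the vector $(g_i|_W)_{i\notin I}$ lies in $\prod_{i\notin I}E_i$ with probability at least $p^{-K'}$. This vector is a linear function of $\bz$. Let $\mathcal L$ be its image and $Z$ its kernel.

Consider the components of an element of $\mathcal L$ in order. When the earlier ones are given, the $i$th ranges over a flat of some dimension $e_i$, and $\sum e_i=\dim\mathcal L$. Lemma \ref{lem/large} therefore shows that
\[
\Bigl|\mathcal L\cap\prod_{i\notin I}E_i\Bigr|\le p^{\beta\dim\mathcal L}.
\]
By Lemma \ref{lem/spread}, each point of $\mathcal L$ has probability at most $p^{-\alpha\dim\mathcal L}$. Hence $p^{-K'}\le p^{-\delta\dim\mathcal L}$, and so $\codim Z\le K'/\delta$.

Let $Y$ be the space of $\by$ with $y_i=0$ for $i\in I$ and $\sum_ic_{ij}y_i=0$ for $j\in J$. Then $\Gamma$ vanishes on $W\times Y\times Z$. On $Y\times Z$, the vanishing of $\Gamma(\,\cdot\,,\by,\bz)$ thus amounts to $\codim W$ homogeneous equations. It follows that
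\[
\GR(\Gamma)\le\codim W+\codim Y+\codim Z\ll_\eps D^2.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{Thm3}}
We may assume that $\eps\le1/3$. By Lemma \ref{lem/Cauchy}, it suffices to show that $\E\,e_p(\Gamma)\ll p^{-2^dK}$. For $d=3$ this is Lemma \ref{lem/tri}.

For $d\ge4$ put $r=\GR(\Gamma)$, and let $\Gamma_{\boldsymbol t}$ be the trilinear form obtained by fixing $\boldsymbol t=(\by_4,\ldots,\by_d)$. Consider
\[
X=\{\boldsymbol t:\ \GR(\Gamma_{\boldsymbol t})\le r/2\}.
\]
This set is closed, by semicontinuity of dimension in a family of cones, and its degree is $O_{n,d}(1)$ by elimination. Counting the dimensions of the fibres over $X$ in the variety defining $\GR(\Gamma)$, we find that $\codim X\ge r/2$.

A closed set $X$ contains at most $(\deg X)N^{\dim X}$ points of a product of sets of size $N$; see \cite{HS}. The law of $\boldsymbol t$ is a convex combination of uniform measures on such products with $N=\lfloor p^{1/3}\rfloor$. Hence $\Pr(\boldsymbol t\in X)\ll p^{-r/6}$. For $\boldsymbol t\notin X$ we apply Lemma \ref{lem/tri} to $\Gamma_{\boldsymbol t}$. Both contributions are $O(p^{-2^dK})$ if $C_2$ is large enough.\qed

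\subsection{Completion of the proof of Theorem \ref{Thm1}}
Only part (ii) remains. We keep the notation of \eqref{Delta}. The Birch rank $r$ of $\bF$ is at least $M$, and we may suppose that the $F_s$ are homogeneous. If $v_1,\ldots,v_n$ are the columns of $g$, then the entries of the matrix defining $\Delta(\bF\circ g)$ are the directional derivatives $\partial_{v_{i_1}}\cdots\partial_{v_{i_d}}F_s$.

We work over $\overline{\F}_p$. For a nonzero array $c=(c_{s,i_1,\ldots,i_{d-1}})$, let $Z_c$ be the variety of tuples $(v_i)$, $i\in I_1\cup\cdots\cup I_{d-1}$, for which the linear form
\[
\sum c_{s,i_1,\ldots,i_{d-1}}\,\partial_{v_{i_1}}\cdots\partial_{v_{i_{d-1}}}F_s
\]
is zero. Choose $(i_1,\ldots,i_{d-1})$ so that $H=\sum_sc_{s,i_1,\ldots,i_{d-1}}F_s$ is a nontrivial combination. Consider the linear space on which $v_{i_1}=\cdots=v_{i_{d-1}}=v$ and all other $v_i$ vanish. Since $p>d$, it meets $Z_c$ in $\{\nabla H(v)=\boldsymbol 0\}$, which has codimension at least $r$ in that space. Every component of the cone $Z_c$ contains the origin, so $\codim Z_c\ge r$.

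The array $c$ ranges over a projective space of dimension $M-1<r$. Hence some tuple $(v_i)$ lies in no $Z_c$, and for this tuple the $M$ linear forms $\partial_{v_{i_1}}\cdots\partial_{v_{i_{d-1}}}F_s$ are independent. We can then choose the $v_i$, $i\in I_d$, so that $\Delta(\bF\circ g)\ne0$.

Thus $\Delta(\bF\circ g)$ is a nonzero polynomial of degree $dM$ in the entries of $g$. It has at most $dMp^{n^2-1}$ zeros over $\F_p$, while $|\mathrm{GL}_n(\F_p)|\gg p^{n^2}$. This proves (ii).\qed

\end{document}
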